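\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\Lambda}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Rayleigh-Taylor breakdown and turning\\ for the Muskat problem with arbitrary viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Muskat problem for two fluids with arbitrary positive viscosities. In the plane, we prove that Rayleigh-Taylor breakdown and turning both occur for open sets of stable graphs. When the viscosities differ, each can occur without the other. Turning persists under small surface tension, as conjectured by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez. In three dimensions, any viscosity jump allows breakdown from data that are arbitrarily small in the critical space $W^{1,\infty}\cap H^2$.
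\end{abstract}

\section{Introduction}

The Muskat problem describes the motion of the boundary between two immiscible fluids in a porous medium. Fluid $j$ has constant viscosity $\mu^j>0$ and density $\rho^j$, occupies a domain $\Omega^j(t)$, and obeys Darcy's law:
\begin{equation}\label{darcy}
\mu^ju=-\nabla p^j-\rho^je_y,\qquad \dv u=0,\qquad u\in L^2 .
\end{equation}
We write points as $(x,y)$, with $x\in\T=\R/2\pi\mathbb Z$ in the planar case ($d=1$) and $x\in\R^2$ in the three-dimensional case ($d=2$). Fluid 1 lies above fluid 2 and is lighter. We choose units so that
$$
\rho^2-\rho^1=1,\qquad \mu^1+\mu^2=1,\qquad A=\mu^2-\mu^1\in(-1,1).
$$
The normal velocity is continuous across the interface $z(\al,t)$ and transports it. The pressure jump is $p^2-p^1=\tau\kappa$, where $\tau\ge0$ is the surface tension and $\kappa$ is the divergence of the unit normal pointing into $\Omega^1$.

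Let $N$ be the normal pointing into $\Omega^1$ whose length is the area element. For $\tau=0$ the problem is parabolic where the Rayleigh-Taylor (R-T) function
\begin{equation}\label{RT}
\sigma=-(\nabla p^2-\nabla p^1)\cdot N=N\cdot e_y+A\,u\cdot N
\end{equation}
is positive. The symbol $\sigma$ always refers to the problem with $\tau=0$. Local existence under the condition $\inf\sigma>0$ is known for all viscosities \cite{CCG,NP,MP}, and in the plane even at critical regularity \cite{AMW}.

For $d=1$ and $A=0$ we have $\sigma=\pa_\al z_1$, so losing the R-T condition is the same as turning over. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} proved that this happens for an open set of graphs in $H^4$. They conjectured that turning survives a small surface tension \cite[Remark 1.4]{CCFGL}. Later work established loss of smoothness after turning \cite{CCFG}, shifts of stability \cite{CGZ}, turning in confined and inhomogeneous media \cite{BCG,GG}, and singularities on the half-plane \cite{Z}. All of these concern equal viscosities and $\tau=0$. The vanishing surface tension limit of \cite{FN} concerns graphs with $\inf\sigma>0$, so it does not reach a turning point.

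In the opposite direction, if $A=0$, three-dimensional solutions are global when the slope is small \cite{Cam}, or when the data are Lipschitz and small in $\dot H^2$ \cite{GL}. In the one-phase problem, which corresponds to $|A|=1$, periodic Lipschitz graphs remain graphs for all time \cite{DGN}. For $0<|A|<1$, solutions are global for data small in the Wiener norm \cite{GGPS} or in $\dot B^1_{\infty,1}$ \cite{Ng}. To our knowledge, neither breakdown nor turning has been proved for the full range $0<|A|<1$. There $\sigma$ is a nonlocal function of the interface, and even its initial positivity requires proof.

Our main results are the following.

\begin{thm}\label{plane}
Let $d=1$ and let $\mu^1,\mu^2>0$ be arbitrary. There are nonempty open sets $\mathcal O_1,\mathcal O_2\subset H^4(\T)$ of initial graphs with $\sigma>0$, and numbers $T_1,T_2,\tau_0>0$, with these properties.
\begin{enumerate}
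\item[(i)] For data in $\mathcal O_1$ and $\tau=0$, the solution exists on $[0,T_1]$, and $\sigma(\cdot,T_1)<0$ on a nonempty open interval. If $\mu^1\ne\mu^2$, the interface is a graph of bounded slope throughout $[0,T_1]$.
\item[(ii)] For data in $\mathcal O_2$ and every $\tau\in[0,\tau_0]$, the solution exists on $[0,T_2]$, and $\pa_\al z_1(\cdot,T_2)<0$ on a nonempty open interval. If $\mu^1\neq\mu^2$ and $\tau=0$, then $\sigma>0$ throughout $[0,T_2]$.
\end{enumerate}
\end{thm}

The case $\mu^1=\mu^2$, $\tau=0$ is the theorem of \cite{CCFGL}, and part (ii) proves their conjecture.

\begin{thm}\label{space}
Let $d=2$, $\tau=0$ and $\mu^1\ne\mu^2$. For every $\ep>0$ and $\nu>1$ there are $T\in(0,\ep)$ and a nonempty open set in $H^4(\R^2)$ of initial graphs with $\inf\sigma>0$ such that the following holds. The solution $y=f(x,t)$ exists on $[0,T]$ and satisfies
$$
\sup_{0\le t\le T}\big(\|f\|_{W^{1,\infty}}+\|f\|_{H^2}+\|f\|_{B^2_{2,\nu}}\big)<\ep,
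$$
and $\sigma(\cdot,T)<0$ on a nonempty open set.
\end{thm}

\begin{rem}
Both restrictions in Theorem \ref{space} are necessary. If $\mu^1=\mu^2$, then $\sigma\equiv1$ on graphs. If $\nu=1$, then $B^2_{2,1}\subset\dot B^1_{\infty,1}$, and the estimates of \cite{Ng} show that $\sigma=1+Af_t$ stays close to $1$. We make no claim about loss of smoothness at later times, nor about small data in the plane.
\end{rem}

The argument is organized as follows. Section 2 writes the problem as a scalar equation. Section 3 produces analytic solutions that pass through a critical interface, provided a certain sign condition holds. Section 4 shows that these solutions are stable under $H^4$ perturbations and small surface tension, up to a time beyond the critical one. This scheme, with a strip of analyticity that first opens and then shrinks exponentially, comes from \cite{CCFGL}. Our implementation uses only the linearized operator and translation invariance, in the spirit of the parameter trick of \cite{An}.

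The main work is to construct the critical interfaces. Section 5 uses very tall curves, for which $\sigma$ has an explicit limit. The limit is a form of the vertical equilibrium approximation \cite{Y}; see also \cite{O}. Section 6 uses many small bumps at widely separated scales to make the field almost tangent to the interface at one point. This mechanism is akin to the gradient singularities of \cite{Me}. One further bump then destroys the R-T condition.

\section{The contour equation}

We write $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle_s$ for the norm and inner product of $H^s$, and $\la=(-\Delta)^{1/2}$.

\subsection{The equation of motion}

To follow a curve slightly past a vertical tangent, we use oblique graphs
$$
z(\al)=(\al,0)+f(\al)e,\qquad e=(-\beta,1),
$$
with $\beta$ a constant. For $d=2$ we take $\beta=0$. Then $N=(-\nabla f,1-\beta\pa_1f)$, $e\cdot N=1$ and $f_t=u\cdot N$. For $d=1$, the curve is an ordinary graph when $\pa_\al z_1=1-\beta f'>0$.

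Given $g$, let $q^j$ be harmonic in $\Omega^j$, with $\nabla q^j\in L^2$ and
$$
q^2-q^1=g,\qquad \frac{N\cdot\nabla q^1}{\mu^1}=\frac{N\cdot\nabla q^2}{\mu^2}=:\mathcal L(f)g\qquad\text{on the interface.}
$$
Taking $q^j=p^j+\rho^jy$ in \eqref{darcy} gives
\begin{equation}\label{eq}
f_t=\Phi(f)+\tau\Psi(f),\qquad \Phi(f)=-\mathcal L(f)f,\quad \Psi(f)=-\mathcal L(f)\kappa(f),
\end{equation}
and $\sigma(f)=1-\beta\pa_1f+A\Phi(f)$. The curvature is $\kappa(f)=-f''/|N|^3$ for $d=1$ and $\kappa(f)=-\dv(\nabla f/|N|)$ for $d=2$. In both cases it is the divergence of an analytic function of $\nabla f$. All these maps commute with translations in $\al$.

By a solution we mean $f\in C_tH^4\cap L^2_tH^{9/2}$ with $\tau f\in L^2_tH^{11/2}$. If $\tau=0$, we also require that after the initial time $f$ be, locally in $t$, continuous with values in one of the analytic spaces $H^4_h$, $h>0$, of Section 3. Our solutions are unique in this class.

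\subsection{Analytic dependence and linearization}

We use the standard theory of transmission problems. Let $\mu=\mu^j$ in $\Omega^j$, and let $\mathcal H^k$ be the space of functions in $H^k$ on each side of the interface. Suppose the interface and a uniformly positive symmetric matrix $\sa$ are smooth with bounded derivatives. For $F\in L^2$, the equation $\dv(\mu^{-1}\sa\nabla v)=\dv F$ has a solution with $\|\nabla v\|_{L^2}\le C\|F\|_{L^2}$, unique up to constants. On concentric balls $B_1\subset B_2$, tangential difference quotients give
\begin{equation}\label{ell}
\|\nabla v\|_{\mathcal H^k(B_1)}\le C_k\big(\|\nabla v\|_{L^2(B_2)}+\|F\|_{\mathcal H^k(B_2)}\big).
\end{equation}
Summing over balls shows that $F\mapsto\nabla v$ is bounded on $\mathcal H^k$.

\begin{lemma}\label{hol}
Let $f_0\in H^\infty$ be real and $s\in\{7/2,9/2,\dots\}$. Then $f\mapsto\mathcal L(f)$ extends to a bounded holomorphic map from a complex $H^s$ ball centered at $f_0$ into the bounded operators $H^s\to H^{s-1}$.
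\end{lemma}

\begin{proof}
Let $\mathcal Ef(\al,y)=\omega(\delta y\langle D\rangle)f$, where $\omega\in C_c^\infty$ and $\omega(0)=1$. Then $\mathcal E:H^s\to H^{s+1/2}$ is bounded, and $|\pa_y\mathcal Ef_0|<1/2$ if $\delta$ is small. Put
$$
Z(\al,y)=(\al,0)+(y+\mathcal Ef)e,\qquad \sa(f)=(\det DZ)\,DZ^{-1}DZ^{-T}.
$$
Write $q\circ Z=v+\mathbf 1_{y<0}\mathcal Eg$. The problem becomes
$$
\dv(\mu^{-1}\sa(f)\nabla v)=-\dv(\mu^{-1}\mathbf 1_{y<0}\,\sa(f)\nabla\mathcal Eg),
$$
with a flat interface. The space $\mathcal H^{s-1/2}$ is an algebra, and $\sa(f)-\sa(f_0)$ is holomorphic in $f$ with values in it. A Neumann series around $\sa(f_0)$ shows that $\nabla v\in\mathcal H^{s-1/2}$ is holomorphic in $f$. Finally, $\mathcal L(f)g$ is the trace of $\mu^{-1}e_y\cdot\sa(f)\nabla(q\circ Z)$ on $y=0$.
\end{proof}

Let $G^2q=N\cdot\nabla q$ and $G^1q=-N\cdot\nabla q$ be the Dirichlet-Neumann operators of $\Omega^2$ and $\Omega^1$. For $f\in H^\infty$, each is, modulo an operator of order zero, the pseudodifferential operator with symbol
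$$
\lambda=|\xi|\quad(d=1),\qquad \lambda=\big(|N|^2|\xi|^2-(\nabla f\cdot\xi)^2\big)^{1/2}\quad(d=2);
$$
see \cite{AM,La}. Define $m(f)=\inf_{\al,\,|\xi|=1}\lambda\sigma/|N|^2$. It has the same sign as $\inf\sigma$.

\begin{lemma}\label{gar}
For real $f\in H^\infty$ and complex $g$,
\begin{align*}
\Re\langle D\Phi(f)g,g\rangle_4&\le-m(f)\|g\|_{9/2}^2+C\|g\|_4^2,\\
\Re\langle D\Psi(f)g,g\rangle_4&\le-c\|g\|_{11/2}^2+C\|g\|_4^2 .
\end{align*}
The constants $c,C>0$ are uniform for $f$ in compact subsets of $H^\infty$.
\end{lemma}

\begin{proof}
Let $\dot q^j$ be the variation of $q^j$ at a fixed point of space when $f$ varies in the direction $g$. On the interface, $q^2-q^1-y=0$ and its gradient is $-\sigma N/|N|^2$. Hence $\dot q^2-\dot q^1=\sigma g/|N|^2$. Since $u^j$ is divergence free, varying $\Phi=u^j\cdot N$ gives
$$
\mu^jD\Phi(f)g=-N\cdot\nabla\dot q^j-\mu^j\dv_\al(g\,b^j),\qquad b^j=(u^j_x+\beta u^j_y)\circ z,
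$$
where $u^j_x,u^j_y$ are the horizontal and vertical components of $u^j$. Adding the two identities,
$$
D\Phi(f)g=-G^2\Big(\frac{\sigma g}{|N|^2}\Big)-\dv_\al\big(g(\mu^1b^1+\mu^2b^2)\big)+(G^1-G^2)\dot q^1 .
$$
By the proof of Lemma \ref{hol} and interpolation, the trace of $\dot q^1$ is bounded in $\dot H^{1/2}\cap\dot H^4$ by $C\|g\|_4$. So the last term is bounded on $H^4$. The middle term is a real transport term and contributes at most $C\|g\|_4^2$. Now apply the sharp G\aa rding inequality, which says that a first order operator with nonnegative principal symbol is bounded below \cite[Theorem 18.1.14]{H}. Used with the symbol $\lambda\sigma/|N|^2-m|\xi|$, it gives the first estimate.

Similarly, $\mathcal L(f)g=G^2g+(G^2-G^1)q^1$. Hence $D\Psi(f)+G^2D\kappa(f)$ is bounded from $H^{11/2}$ to $H^{7/2}$. The third order operator $G^2D\kappa(f)$ has a uniformly positive principal symbol, and G\aa rding's inequality gives the second estimate.
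\end{proof}

\section{Analytic solutions through a critical interface}

Let $\zeta$ range over the $2d$ signed coordinate vectors. Define $H^s_h$ by the norm
$$
\|g\|_{s,h}^2=\sum_\zeta\|g(\cdot+ih\zeta)\|_s^2=\int\langle\xi\rangle^{2s}\sw_h(\xi)|\hat g|^2d\xi,\qquad \sw_h=2\sum_{k=1}^d\cosh(2h\xi_k).
$$
The integral is a sum when $d=1$. From $t\tanh t\ge t-1$ we obtain, for $0<h\le1$,
\begin{equation}\label{weight}
\Big(\frac{\langle\xi\rangle}2-\frac1h\Big)\sw_h\le\pa_h\sw_h\le2\langle\xi\rangle\sw_h .
\end{equation}
Suppose the translates $f(\cdot+ih'\zeta)$, $|h'|\le h$, stay in the domain given by Lemma \ref{hol}. Then
\begin{equation}\label{shift}
\Phi(f)(\cdot+ih\zeta)=\Phi\big(f(\cdot+ih\zeta)\big).
\end{equation}
Indeed, the Fourier transform of $\Phi(f(\cdot+w\zeta))$ is holomorphic in $w$, and it equals $e^{iw\zeta\cdot\xi}\widehat{\Phi(f)}$ for small real $w$. The same holds for $\Psi$ and for the differentials of both maps.

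Let $f_0$ be real and lie in some $H^{7/2}_{h_0}$ with $h_0>0$. By Lemma \ref{hol} and \eqref{shift}, for small $h'<h$,
$$
\|\Phi(f)-\Phi(\tilde f)\|_{7/2,h'}\le\frac C{h-h'}\|\Phi(f)-\Phi(\tilde f)\|_{5/2,h}\le\frac{C}{h-h'}\|f-\tilde f\|_{7/2,h}
$$
on an $H^{7/2}_h$ ball of fixed radius around $f_0$. This is the hypothesis of the abstract Cauchy-Kowalewski theorem \cite{Ni}. It gives a unique solution $f^*\in C^1([-T,T];H^{7/2}_h)$ of $f_t=\Phi(f)$ with $f^*(0)=f_0$, for some $T,h>0$. After decreasing $h$, the index $7/2$ may be replaced by any other. We call $f^*$ an \emph{analytic solution}.

Let $\mathcal S(f)$ denote either $\sigma(f)$ or $1-\beta\pa_1f$. Its time derivative along the flow is $\dot{\mathcal S}(f)=D\mathcal S(f)\Phi(f)$. A continuous path $f_\theta\in H^\infty$, $\theta\in[\theta_-,\theta_+]$, is \emph{$\mathcal S$-crossing} if
\begin{enumerate}
\item $\inf\mathcal S(f_{\theta_-})>0>\inf\mathcal S(f_{\theta_+})$;
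\item $\dot{\mathcal S}(f_\theta)(\al)<0$ whenever $\mathcal S(f_\theta)(\al)=\inf\mathcal S(f_\theta)=0$.
\end{enumerate}

\begin{lemma}\label{cross}
Given an $\mathcal S$-crossing path, there is an analytic solution $f^*$ on an interval $[-T,T]$ such that $\inf\mathcal S(f^*(t))$ is positive for $t<0$ and negative for $t>0$. We may take $T$ arbitrarily small, and $f^*(t)$ arbitrarily close in $H^4$ to one of the $f_\theta$ for all $t$.
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the projection onto frequencies $|\xi|\le n$. Then $\Pi_nf_\theta\to f_\theta$ in every $H^s$, uniformly in $\theta$. For large $n$ there is $\theta_n$ such that $f_0=\Pi_nf_{\theta_n}$ satisfies $\inf\mathcal S(f_0)=0$. The zeros of $\mathcal S(f_0)$ lie in a fixed compact set, because $\mathcal S\to1$ uniformly at infinity when $d=2$.

For large $n$ we have $\dot{\mathcal S}(f_0)<0$ at all these zeros. Otherwise a convergent subsequence would contradict property 2. Let $f^*$ be the analytic solution through $f_0$. For small $|t|$, we have $\pa_t\mathcal S\le-c<0$ on a neighborhood of the zero set and $\mathcal S\ge c$ outside it. The conclusion follows.
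\end{proof}

\section{From one analytic solution to an open set in $H^4$}

\begin{prop}\label{stab}
Let $f^*$ be an analytic solution on $[-T,T]$ with $\inf\sigma(f^*(t))>0$ for $t<0$. There are $T'\in(0,T]$ and $\ep_0,C>0$ with the following property. If
$$
\ep_1:=\|f_0-f^*(-T)\|_4+\tau\le\ep_0,
$$
then \eqref{eq} has a unique solution on $[-T,T']$ with $f(-T)=f_0$. It is analytic in $\al$ for $t>-T$, and $\sup_t\|f-f^*\|_4\le C\ep_1$.
\end{prop}

\begin{proof}
\emph{Step 1: tame estimates.} For $f$ in a small complex $H^4$ neighborhood of the compact set $f^*([-T,T])$, we claim that
\begin{equation}\label{tame}
\|D^2\Phi(f)[v,w]\|_{7/2}\le C\mathcal N_{9/2},\qquad \|D^2\Psi(f)[v,w]\|_{5/2}\le C\mathcal N_{11/2},
\end{equation}
where
$$
\mathcal N_s=\|v\|_s\|w\|_4+\|v\|_4\|w\|_s+\|f\|_s\|v\|_4\|w\|_4 .
$$
By Lemma \ref{hol}, the differentials of $\Phi:H^{7/2}\to H^{5/2}$ are bounded there. Translation invariance gives
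$$
\pa_kD^2\Phi(f)[v,w]=D^3\Phi(f)[\pa_kf,v,w]+D^2\Phi(f)[\pa_kv,w]+D^2\Phi(f)[v,\pa_kw],
$$
which proves the first bound. For the second, apply Leibniz's rule to $\mathcal L(f)\kappa(f)$. Then use Lemma \ref{hol} with $s=7/2$, and Moser's estimates in $H^{9/2}$ for functions of $\nabla f$.

\emph{Step 2: the linear problem.} Put $\mathcal M=D\Phi(f^*)+\tau D\Psi(f^*)$ and $m(t)=m(f^*(t))$. By \eqref{tame}, replacing $f^*$ by $f^*(\cdot+ih\zeta)$ changes $D\Phi:H^{9/2}\to H^{7/2}$ and $D\Psi:H^{11/2}\to H^{5/2}$ by $O(h)$ in norm. Lemma \ref{gar} and \eqref{shift} therefore give constants $h_0,C_0,c>0$ such that
\begin{equation}\label{coer}
\Re\langle\mathcal Mg,g\rangle_{4,h}\le(C_0h-m(t))\|g\|^2_{9/2,h}-c\tau\|g\|^2_{11/2,h}+C\|g\|_{4,h}^2
\end{equation}
for $0\le h\le h_0$ and $\tau\le1$.

Choose $m_0>0$ and $t_a\in(-T,0)$ such that $m\ge3m_0$ on $[-T,t_a]$ and $m_0(t_a+T)\le\min(h_0,m_0/C_0)$. Set
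$$
h(t)=m_0(t+T)\quad(t\le t_a),\qquad h(t)=h(t_a)e^{-12C_0(t-t_a)}\quad(t\ge t_a).
$$
Let $h_*=h(T)>0$. Since $m$ is continuous and $m\ge0$ on $[-T,0]$, there is $T'>0$ with $m\ge-C_0h_*$ on $[-T,T']$.

The motion of the strip contributes $\frac{h'}2\int\langle\xi\rangle^8\pa_h\sw_h|\hat g|^2$ to $\frac12\frac d{dt}\|g\|^2_{4,h(t)}$. By \eqref{weight}, this term is at most $m_0\|g\|_{9/2,h}^2$ for $t<t_a$. For $t>t_a$ it is at most $-3C_0h\|g\|^2_{9/2,h}+C\|g\|^2_{4,h}$. Adding \eqref{coer}, the total coefficient of $\|g\|^2_{9/2,h}$ is at most $-\min(m_0,C_0h_*)$ throughout $[-T,T']$.

Thus the equation $g_t=\mathcal Mg+R_1+\tau R_2$, written for the unknown $\sw_{h(t)}(D)^{1/2}g$, is a coercive variational evolution equation. The pivot space is $H^4$, and the energy space is $H^{9/2}$ if $\tau=0$ and $H^{11/2}$ if $\tau>0$. By Lions' theorem \cite[Chapter 3]{LM}, it has a unique solution, which is continuous in the pivot space and satisfies the energy identity. Hence, uniformly in $\tau\in[0,1]$,
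\begin{equation}\label{lin}
\|g\|_Y\le C\big(\|g(-T)\|_4+\|R_1\|_{L^2_tH_h^{7/2}}+\sqrt\tau\|R_2\|_{L^2_tH_h^{5/2}}\big),
\end{equation}
where
$$
\|g\|_Y^2=\sup_t\|g\|^2_{4,h(t)}+\int_{-T}^{T'}\big(\|g\|_{9/2,h(t)}^2+\tau\|g\|^2_{11/2,h(t)}\big)dt .
$$

\emph{Step 3: the fixed point.} The function $f=f^*+g$ solves \eqref{eq} when
\begin{align*}
R_1&=\Phi(f^*+g)-\Phi(f^*)-D\Phi(f^*)g+\tau\Psi(f^*),\\
R_2&=\Psi(f^*+g)-\Psi(f^*)-D\Psi(f^*)g .
\end{align*}
By \eqref{tame} and \eqref{shift}, on a small ball $\|g\|_Y\le\varrho$ the map $g\mapsto(R_1,\sqrt\tau R_2)$ is Lipschitz with constant $C\varrho$ into the spaces in \eqref{lin}. At $g=0$ it has norm $O(\tau)$. The contraction principle gives a solution with $\|g\|_Y\le C\ep_1$.

For uniqueness, use the same estimates with $h\equiv0$, on a short interval starting at a time when two solutions agree. If $\tau>0$, this works at every time: on intervals whose length depends on $\tau$, the third order term absorbs $\|g\|_{9/2}^2$. If $\tau=0$, it works on $[-T,t_a]$, and uniqueness in the Cauchy-Kowalewski theorem applies afterwards.
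\end{proof}

It remains to construct crossing paths.

\section{Tall curves in the plane}

\subsection{An integral equation for $\sigma$}

Let $d=1$ and $\tau=0$, and identify $\R^2$ with $\mathbb C$. The pressure is continuous, and $\Delta p$ is the measure $\sigma\,d\al$ carried by the curve. So $p+\frac12(\rho^1+\rho^2)y$ is the single layer potential of $\sigma$, up to a constant. Averaging the normal component of \eqref{darcy} over the two sides, we get for $\Phi=u\cdot N$
\begin{equation}\label{ie}
\sigma=z_1'+A\Phi,\qquad\Phi=\mathcal K\sigma,
\end{equation}
where
$$
\mathcal K\phi(\al)=\frac1{2\pi}\int_\T\Im\Big[z'(\al)\cot\frac{z(\al)-z(\al')}2\Big]\phi(\al')\,d\al' .
$$
This formulation in terms of $\sigma$ appears in \cite{LVM}. It is valid in any parametrization, and the kernel is smooth.

Both $\mathcal S=\sigma$ and $\mathcal S=z_1'$ transform as densities. Adding a tangential velocity $cz'$ therefore changes $\dot{\mathcal S}$ by $(c\mathcal S)'$, which vanishes at a double zero of $\mathcal S$. So we may check the crossing conditions in any parametrization.

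\subsection{The limit of large height}

Call a function $x(\al)$ \emph{admissible} if $x-\al\in C^\infty(\T)$, $x$ is strictly increasing, and $x'=1$ near $0$ and near $\pi$. We consider the curves
$$
z^L(\al)=x(\al)+iL\cos\al,\qquad L\to\infty,
$$
and write $\sigma_L,\Phi_L,\mathcal K_L$ for the objects in \eqref{ie}.

Put $\T^*=\T\setminus\{0,\pi\}$ and $\check\phi(\al)=\phi(-\al)$. Let $U$ and $V$ be the even and odd parts of $x'$. Let $r$ be the even function given by
$$
r(\al)=\frac{x(\al)-x(-\al)}\pi-1\qquad(0\le\al\le\pi).
$$
It increases from $-1$ to $1$ on $[0,\pi]$, with $r'=2U/\pi$. Define
$$
\Theta_\infty=\frac{1-A^2}{1-Ar},\qquad a_\pm=\frac{\Theta_\infty}{1\mp Ar}>0,\qquad c_\pm=\frac{r-A}{1-Ar}\pm ra_\pm,
$$
and
\begin{equation}\label{limit}
\sigma_\infty=a_+U+a_-V,\qquad\Phi_\infty=c_+U+c_-V,\qquad W=\frac{\Phi_\infty}{\sin\al}.
\end{equation}
The value $\sigma_\infty(\al)$ depends only on $x(\pm\al)$ and $x'(\pm\al)$. On $\T^*$, let $\sigma_\infty^\sharp$ be its derivative with respect to $x$ in the direction $W$.

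\begin{lemma}\label{tall}
As $L\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] $\sigma_L\to\sigma_\infty$ uniformly on $\T$.
\item[(b)] $\sigma_L\to\sigma_\infty$ and $\Phi_L\to\Phi_\infty$ in $C^\infty_{\rm loc}(\T^*)$.
\item[(c)] If $\al_L\to\al_0\in(0,\pi)$ and $\sigma_L(\al_L)=\min\sigma_L=0$, then $L\dot\sigma_L(\al_L)\to\sigma^\sharp_\infty(\al_0)$.
\end{enumerate}
The same is true if $z^L$ is built from admissible functions $x_L\to x$ in $C^\infty$, with $x_L'=1$ on a fixed neighborhood of $\{0,\pi\}$.
\end{lemma}

\begin{proof}
The argument is unchanged when $x$ depends on $L$ as stated, so we suppress that dependence.

\emph{Step 1: the kernel.} With $X=x(\al)-x(\al')$ and $Y=L(\cos\al-\cos\al')$, the kernel of $\mathcal K_L$ is
$$
-\frac1{2\pi}\,\frac{L\sin\al\,\sin X+x'(\al)\sinh Y}{\cosh Y-\cos X}.
$$
Replacing $\sinh Y/(\cosh Y-\cos X)$ by $\sgn Y$ suggests the splitting
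$$
\mathcal K_L=x'\mathcal J+\mathcal R_L,\qquad\mathcal J\phi(\al)=\frac1{2\pi}\int_{-\pi}^\pi\sgn(|\al|-|\al'|)\phi(\al')\,d\al' .
$$
The operator $\mathcal J$ is compact on $C(\T)$, and $\mathcal J\phi$ is even. Also $(\mathcal J\phi)'=(\phi+\check\phi)/\pi$ on $(0,\pi)$, and $\mathcal J\phi(0)=-\mathcal J\phi(\pi)$. We claim that, on $C(\T)$,
\begin{equation}\label{R}
\limsup_{L\to\infty}\|\mathcal R_L\|\le1,\qquad\mathcal R_L\phi\to r\check\phi\quad\text{for every }\phi .
\end{equation}
It suffices to prove the following for every sequence $\al_L\to\bar\al$. The kernel of $\mathcal R_L$ at $\al_L$ converges weakly to $r(\bar\al)\delta_{-\bar\al}$, and its $L^1$ norm tends to $|r(\bar\al)|$.

First let $\al$ range over a compact subset of $\T^*$. Cut off smoothly to small fixed neighborhoods of $\al'=\pm\al$, and substitute $\al'=\pm(\al+w/L)$. This gives
\begin{equation}\label{loc}
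\mathcal R_L\phi(\al)=\sum_\pm\int k^L_\pm(\al,w)\,\phi(\pm(\al+w/L))\,dw+\mathcal T_L\phi(\al).
\end{equation}
The remainder $\mathcal T_L$ is $O(e^{-cL})$ from $L^\infty$ to each $C^j$, since $|Y|\ge cL$ on its support. We have
\begin{equation}\label{k}
\begin{gathered}
|\pa_\al^jk^L_\pm|\le C_je^{-c|w|},\qquad k_+^L\to0,\\
k^L_-\to k:=\frac{-\sin\al\,\sin X_0}{2\pi(\cosh(w\sin\al)-\cos X_0)},\qquad X_0=x(\al)-x(-\al).
\end{gathered}
\end{equation}
Indeed, $Y/w$ is a smooth nonvanishing function of $(\al,w/L)$, and for $k_-^L$ the quantity $X$ stays away from $2\pi\mathbb Z$. This leaves only $k_+^L$ with $|w|\le1$. There $z(\al)-z(\al')=w\,\zeta(\al,w,1/L)$, where $\zeta$ is smooth up to $1/L=0$, nonvanishing, and equal to $-z'(\al)/L$ at $w=0$. So $L^{-1}z'(\al)\cot(w\zeta/2)+2/w$ is smooth, and the real term $2/w$ does not affect the kernel.

The bounds and limits \eqref{k} may also be differentiated with respect to $x$ in smooth directions. The function $k(\al,\cdot)$ has one sign. Since
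$$
\int_\R\frac{\sin X_0}{\cosh Y-\cos X_0}\,dY=2(\pi-X_0)\qquad(0<X_0<2\pi),
$$
we have $\int k\,dw=r(\al)$. This settles the case $\bar\al\in\T^*$.

Now let $\al=\al_L\to0$, and fix a small $\delta>0$. The kernel of $\mathcal R_L$ tends to zero uniformly on $|\al'|\ge\delta$. On $|\al'|<\delta$, we have $X=\al-\al'$, and the kernel of $x'\mathcal J$ has $L^1$ norm $O(\delta)$. Write $\cot(\zeta/2)=2/\zeta+g(\zeta)$. For $|\Re\zeta|\le\pi$,
$$
|g(\zeta)|\le C,\qquad|\Re g(\zeta)|\le\frac{C|\Re\zeta|}{1+|\Im\zeta|^2}.
$$
So the contribution of $g$ to the $L^1$ norm is at most
$$
C\delta+C|\al|\int_\R\frac{L|\al-\al'|}{1+L^2(\al^2-\al'^2)^2}\,d\al'\le C(\delta+|\al|).
$$
To bound the integral, use $|\al-\al'|\le3|\al'|$ where $|\al'|\ge|\al|/2$, and bound the remaining part by $CL\al^2/(1+L^2\al^4)$.

The term $2/\zeta$ contributes
$$
\frac1\pi\,\frac{L\,\pa_\al Q}{1+L^2Q^2},\qquad Q=\frac{\cos\al-\cos\al'}{\al-\al'} .
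$$
Both $\pa_\al Q$ and $\pa_{\al'}Q$ equal $-\frac12+O(\delta^2)$. So this kernel is negative, and its integral over $|\al'|<\delta$ is
$$
\frac{1+O(\delta^2)}\pi\big[\arctan LQ\big]_{\al'=-\delta}^{\al'=\delta}=-1+O(\delta^2)+o(1).
$$
Letting $\delta\to0$ settles the case $\bar\al=0$, since $r(0)=-1$. The case $\bar\al=\pi$ is the same with the opposite sign. This proves \eqref{R}.

\emph{Step 2: proof of (a).} Let $\phi_L$ be bounded in $C(\T)$, with $(I-A\mathcal K_L)\phi_L\to\varkappa x'$ and $\varkappa\in\{0,1\}$. Along a subsequence, $\mathcal J\phi_L$ converges. Since $|A|<1$, \eqref{R} implies that the operators $(I-A\mathcal R_L)^{-1}$ are uniformly bounded and converge strongly. So $\phi_L$ converges uniformly, along that subsequence, to a solution of
$$
\phi=x'(\varkappa+A\mathcal J\phi)+Ar\check\phi .
$$
The even part of this equation says that $(1-Ar)\mathcal J\phi-\varkappa r$ is constant on $[0,\pi]$. The relation $\mathcal J\phi(0)=-\mathcal J\phi(\pi)$ shows that the constant is $-\varkappa A$. Hence
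$$
\mathcal J\phi=\varkappa\,\frac{r-A}{1-Ar},\qquad\phi=\varkappa\sigma_\infty .
$$
The case $\varkappa=0$ shows that $I-A\mathcal K_L$ is uniformly bounded below for large $L$. As $\mathcal K_L$ is compact, the inverses exist and are uniformly bounded. The case $\varkappa=1$ then gives (a). It also gives the uniform limits
$$
\Phi_L\to x'\mathcal J\sigma_\infty+r\check\sigma_\infty=\Phi_\infty,\qquad\Theta_L:=1+A\mathcal J\sigma_L\to\Theta_\infty .
$$
Note that
\begin{equation}\label{sys}
\sigma_L=x'\Theta_L+A\mathcal R_L\sigma_L,\qquad\Theta_L'=\frac A\pi(\sigma_L+\check\sigma_L)\quad\text{on }(0,\pi).
\end{equation}

\emph{Step 3: proof of (b).} The arc-chord constant of $z^L$ is bounded for $L\ge1$. So every derivative of the kernel of $\mathcal K_L$, including derivatives with respect to the curve, is bounded by a power of $L$. By Step 2, the same is then true of each $C^j$ norm of $\sigma_L$ and $\Phi_L$.

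Fix $\al_0\in(0,\pi)$ and put
$$
I_\delta=\{\al:\ ||\al|-\al_0|\le\delta\},\qquad\mathcal V\phi(\al)=\frac A\pi x'(\al)\int_{\al_0}^{|\al|}(\phi+\check\phi)\,d\al' .
$$
Let $\delta$ be small, and suppose $\|\phi_L\|_{L^\infty(\T)}$ is bounded by a power of $L$. We claim that, for $\varkappa\in\{0,1\}$,
\begin{equation}\label{local}
\|\phi_L\|_{L^\infty(I_\delta)}\le C\|(I-A\mathcal R_L-\varkappa\mathcal V)\phi_L\|_{L^\infty(I_{2\delta})}+o(1).
\end{equation}
Let $n_0$ be the norm on the right, and let $n(s)=\|\phi_L\|_{L^\infty(I_s)}$. By \eqref{loc} and \eqref{k}, for $s\le2\delta$,
$$
n(s)\le n_0+\big(|A|+C\delta+o(1)\big)\,n(s+L^{-1/2})+O(e^{-c\sqrt L}).
$$
The factor in parentheses is below a fixed number less than $1$. Iterating about $\delta\sqrt L$ times gives \eqref{local}. The proof uses only $|k^L_\pm|$, so the sign of $k_-^L$ may be reversed.

Differentiate the first equation of \eqref{sys} $j$ times, using \eqref{loc}. We get an equation for $\pa^j\sigma_L$ with kernels $(\pm1)^jk^L_\pm$. Its right side is controlled by local $C^{j-1}$ norms of $\sigma_L$. By induction and \eqref{local}, $\sigma_L$ is bounded in $C^j_{\rm loc}(\T^*)$ for every $j$. So is $\Phi_L=x'\mathcal J\sigma_L+\mathcal R_L\sigma_L$. Together with Step 2, this gives (b).

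\emph{Step 4: proof of (c).} Let $\omega\in C_c^\infty(\T^*)$ equal $1$ near $\pm\al_0$ and wherever $x'\ne1$. Denote by $\sharp$ the derivative along the deformation
$$
z^\sharp=\Phi_L\Big(\frac\omega{\sin\al}+iL(1-\omega)\Big).
$$
Since $z^\sharp\cdot N=L\Phi_L$, we have $\sigma_L^\sharp(\al_L)=L\dot\sigma_L(\al_L)$. Differentiating \eqref{ie} and using Step 2 shows that $\|\sigma^\sharp_L\|_{L^\infty}$ is bounded by a power of $L$.

Near $\pm\al_0$ the deformation is horizontal, with $x^\sharp=W_L:=\Phi_L/\sin\al$, and $W_L\to W$ smoothly there. Thus \eqref{loc} and \eqref{sys} persist on $I_{2\delta}$ with the same operator $\mathcal J$. The motion of the rest of the curve enters $\mathcal R_L^\sharp$ only through $\mathcal T_L^\sharp$, which is exponentially small. Put
$$
\tilde\sigma_L=\sigma_L^\sharp-\frac{\Theta_L^\sharp(\al_0)}{\Theta_L(\al_0)}\,\sigma_L .
$$
Since $\Theta_\infty>0$, this function is also bounded by a power of $L$. Differentiating \eqref{sys}, we get on $I_{2\delta}$
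$$
(I-A\mathcal R_L-\mathcal V)\tilde\sigma_L=W_L'\Theta_L+A\mathcal R_L^\sharp\sigma_L .
$$
By \eqref{k}, the right side converges uniformly to $W'\Theta_\infty+Ar^\sharp\check\sigma_\infty$.

For every $x$, the explicit functions $\sigma_\infty,\Theta_\infty$ satisfy \eqref{sys} with $\mathcal R_L\phi$ replaced by $r\check\phi$. So the corresponding function $\tilde\sigma_\infty$ solves the limit of the last equation. Applying \eqref{local} to $\tilde\sigma_L-\omega\tilde\sigma_\infty$ gives $\tilde\sigma_L\to\tilde\sigma_\infty$ uniformly on $I_\delta$. Finally, $\sigma_L(\al_L)=0$ and $\sigma_\infty(\al_0)=0$, so
$$
\sigma^\sharp_L(\al_L)=\tilde\sigma_L(\al_L)\to\tilde\sigma_\infty(\al_0)=\sigma_\infty^\sharp(\al_0).\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{plane}}

Let $\al_0\in\{\pi/4,3\pi/4\}$ and $M\in\R$. Take $U=1+\varphi'$, where $\varphi$ is odd, smooth and supported near $\pm\al_0$, with
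$$
|\varphi'|<1,\qquad\varphi(\al_0)=\varphi'(\al_0)=0,\qquad\varphi''(\al_0)=M .
$$
At $\al_0$ we then have $U=1$, $U'=M$, $r'=2/\pi$, and $r=-1/2$ or $r=1/2$ according to the choice of $\al_0$. Let $\chi$ be odd and smooth, with $0\le\chi\le1$ on $[0,\pi]$ and $\chi=1$ only at $\al_0$. We take its support so close to $\pm\al_0$ that $r$ has constant sign there. We shall use
$$
\ell:=\frac{a_+}{a_-}=\frac{1+Ar}{1-Ar},\qquad c_+-c_-=r(a_++a_-).
$$
In particular $c_+-c_-\ne0$ at $\al_0$. Below, $C_1$ and $C_2$ depend only on $A$ and $\al_0$.

\emph{Breakdown on a graph.} Let $A\ne0$, and choose $\al_0$ with $Ar(\al_0)<0$. Then $\ell<1$ on the support of $\chi$. For $\theta$ in a small interval $[\theta_-,\theta_+]$ around $1$, put $V=-\theta\chi\ell U$. This defines an admissible $x$ with
$$
x'=U(1-\theta\chi\ell)>0,\qquad\sigma_\infty=a_+U(1-\theta\chi).
$$
So $\min\sigma_\infty$ has the sign of $1-\theta$, and for $\theta=1$ the only zero is $\al_0$. By \eqref{limit},
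$$
U^\sharp=\Big(\frac{c_+U}{\sin\al}\Big)',\qquad V^\sharp=\Big(\frac{c_-V}{\sin\al}\Big)',\qquad r^\sharp=\frac{2c_+U}{\pi\sin\al}\qquad\text{on }(0,\pi).
$$
At $\theta=1$ and $\al=\al_0$ we have $V=-\ell$ and $V'=-\ell M-\ell'$. Since $a_-\ell=a_+$, it follows that
$$
\sigma_\infty^\sharp(\al_0)=\frac{a_+(c_+-c_-)}{\sin\al_0}\,M+C_1 .
$$
Fix $M$ so that this is negative.

For large $L$, the graphs $z^L$ form a $\sigma$-crossing path with $\beta=0$. Property 1 follows from Lemma \ref{tall}(a). If property 2 failed at points $(\theta_L,\al_L)$ with $L\to\infty$, then (a) would force $(\theta_L,\al_L)\to(1,\al_0)$, contradicting (c). Lemma \ref{cross} and Proposition \ref{stab} now give (i) for $A\ne0$, after a shift of time.

\emph{Turning.} Let $A$ be arbitrary, choose $\al_0$ with $Ar(\al_0)\ge0$, and put $V=-\chi U$. Then
$$
x'=U(1-\chi),\qquad\sigma_\infty=a_+U(1-\chi/\ell),\qquad W'(\al_0)=\frac{c_+-c_-}{\sin\al_0}\,M+C_2 .
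$$
Thus $x'\ge0$ vanishes only at $\al_0$. If $A\ne0$, then $\ell>1$ on the support of $\chi$, so $\min\sigma_\infty>0$. Fix $M$ with $W'(\al_0)<0$.

Near $\al_0$ the curve may be moved horizontally, with velocity $W_L/L$. By Lemma \ref{tall}, we can fix $L$ so that $\pa_t\pa_\al z_1(\al_0)<0$, and so that $\sigma_L>0$ everywhere if $A\ne0$.

Since $z_2'(\al_0)<0$, we have $(z_1+\beta z_2)'>0$ everywhere for small $\beta<0$. So the curve is an oblique graph, given by some $f\in C^\infty(\T)$. For $\mathcal S=1-\beta f'$ we have $\mathcal S(\theta f)=1-\theta+\theta\mathcal S(f)$. Hence the path $\theta f$, with $\theta$ near $1$, is $\mathcal S$-crossing.

Let $f^*$ be given by Lemma \ref{cross}. If $A\ne0$, then $\sigma(f^*)>0$ on $[-T,T]$ by continuity. If $A=0$, then $\sigma=\mathcal S$. In both cases Proposition \ref{stab} applies. The curve $f^*(-T)$ is a smooth ordinary graph, and the change between the two graph parametrizations is continuous in $H^4$ near it. So all ordinary graphs in an $H^4$ neighborhood of this curve satisfy (ii), for all small $\tau\geq0$. When $A=0$, (i) follows from (ii). \qed

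\section{Small graphs in three dimensions}

Throughout this section $d=2$, $\tau=0$ and $A\ne0$.

\subsection{Inserting a small scale}

For a graph $y=\psi(x)$ and $(\gamma,E)\in\R\times\R^2$, let $P$ be the continuous weak solution of
\begin{equation}\label{model}
\dv(\mu^{-1}\nabla P)=0,\qquad P=E\cdot x+\mu^j\gamma y-q^j\ \text{ in }\Omega^j,\qquad\nabla q^j\in L^2 .
\end{equation}
Define
$$
\Sigma(\psi;\gamma,E)=\mu^{-1}\nabla P\cdot N,\qquad\dot\Sigma=D_\psi\Sigma\big[(\Sigma-\gamma)/A\big].
$$
Flattening as in Lemma \ref{hol} shows that the solution exists and depends analytically on $\psi$. The function $\Sigma$ is linear in $(\gamma,E)$, and $\dot\Sigma$ is quadratic.

For $(\gamma,E)=(1,0)$ we have $\mu^{-1}\nabla P=e_y+Au$, so that $\Sigma=\sigma(\psi)$ and $\dot\Sigma=\dot\sigma(\psi)$. If $\psi$ vanishes near the origin, we call $(\Sigma(0),\nabla_xP(0,0))$ the \emph{state} of $(\psi;\gamma,E)$. The state of a function $f$ means that of $(f;1,0)$.

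\begin{lemma}\label{zoom}
Let $f\in C_c^\infty$ vanish near the origin and have state $(\gamma,E)$. Let $\psi\in C_c^\infty$, $f_\delta=f+\delta\psi(\cdot/\delta)$ and $\Sigma=\Sigma(\psi;\gamma,E)$. As $\delta\to0$, the following hold.
\begin{enumerate}
\item[(a)] $\phi_\delta:=(\sigma(f_\delta)-\sigma(f))(\delta\,\cdot)\to\Sigma-\gamma$ in every $H^k(\R^2)$.
\item[(b)] If $\psi$ vanishes near the origin, the state of $f_\delta$ tends to that of $(\psi;\gamma,E)$.
\item[(c)] $\delta\,\dot\sigma(f_\delta)(\delta\,\cdot)\to\dot\Sigma$ locally uniformly.
\end{enumerate}
The limits are uniform over the profiles $\theta\psi$, $1/2\le\theta\le2$.
\end{lemma}

\begin{proof}
Rescale lengths by $1/\delta$. The graph of $f$ becomes that of $f^\delta=\delta^{-1}f(\delta\,\cdot)$. It is flat on $|x|<c/\delta$, and its derivatives are uniformly bounded. Let $P^\delta$ and $\mu_\delta$ be the corresponding rescaled potential and viscosity, and let $\mu_0$ be the viscosity for the flat interface. On each closed half of any fixed ball, $\nabla P^\delta\to(E,\mu_0\gamma)$ smoothly.

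Let $Z(x,y)=(x,y+\psi(x)\omega(y))$, where $\omega\in C_c^\infty$, $\omega(0)=1$ and $2|\psi\omega'|<1$. This diffeomorphism is the identity outside a fixed ball. For small $\delta$ it maps the graph of $f^\delta$ to that of $f^\delta+\psi$. Let $\sa$ be its matrix, as in Lemma \ref{hol}. Write the rescaled potential of $f_\delta$, composed with $Z$, as $P^\delta+v_\delta$. Then
$$
\dv(\mu_\delta^{-1}\sa\nabla v_\delta)=-\dv\big(\mu_0^{-1}(\sa-I)\nabla P^\delta\big),\qquad\nabla v_\delta\in L^2 .
$$
The source has fixed compact support and converges in every $\mathcal H^k$. Let $v_0$ solve the limit equation, which is \eqref{model} pulled back by $Z$. The energy estimate gives
$$
\|\nabla(v_\delta-v_0)\|_{L^2}\le C\|(\mu_\delta^{-1}-\mu_0^{-1})\nabla v_0\|_{L^2}+o(1)\to0 .
$$
By \eqref{ell}, $\nabla v_\delta$ converges in $\mathcal H^k$ on every ball, and its $\mathcal H^k$ norm outside a large ball is uniformly small. Taking traces gives (a) and (b). We also see that the gradient of the rescaled potential of $f_\delta$ is uniformly bounded, with all its derivatives on each side.

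For (c), we first record the variation of \eqref{model} when a graph moves in the direction $g$. Extend $g$ off the graph to a function $\tilde g(x,y)$, and pull back by $(x,y+t\tilde g)$. The variation $\dot P$ has gradient in $L^2$ and satisfies
\begin{equation}\label{var}
\dv\big(\mu^{-1}(\nabla\dot P+\dot\sa\nabla P)\big)=0,\qquad D\Sigma[g]=\mu^{-1}(\nabla\dot P+\dot\sa\nabla P)\cdot N,
\end{equation}
where $\dot\sa=\pa_y\tilde g\,I-e_y\otimes\nabla\tilde g-\nabla\tilde g\otimes e_y$. We apply this to the two terms of
$$
\Phi(f_\delta)=A^{-1}\phi_\delta(\cdot/\delta)+\Phi(f).
$$

For the first term, work in the rescaled variables with $\tilde g=A^{-1}\phi_\delta(x)\,\omega(y-f^\delta(x)-\psi(x))$. By (a), the source $\mu^{-1}\dot\sa\nabla P$ converges in $L^2(\R^3)$ and locally in every $\mathcal H^k$. The argument above shows that this term contributes $\dot\Sigma$ to the limit in (c).

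For the second term, work in the original variables with $\tilde g=\Phi(f)(x)\omega_1(y)$, where $\omega_1\in C_c^\infty$ equals $1$ near the range of $f_\delta$. The source is bounded in $L^2\cap L^\infty$. By the energy estimate and the De Giorgi-Nash theorem \cite[Theorem 8.24]{GT}, $\dot P$ has a uniform H\"older modulus of continuity near the origin. So the oscillation of $\dot P(\delta\,\cdot)$ on any fixed ball tends to zero. This function solves the rescaled equation \eqref{var}, with a source that is $O(\delta)$ in every $\mathcal H^k_{\rm loc}$. Caccioppoli's inequality and \eqref{ell} show that the second term contributes zero.

All these arguments apply equally along a convergent sequence of values of $\theta$, which gives the uniformity.
\end{proof}

Since $\Sigma\to\gamma$ at infinity and $\sigma(f)(\delta\,\cdot)\to\gamma$ locally uniformly, part (a) implies
\begin{equation}\label{inf}
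\inf\sigma(f_\delta)\to\min\big(\inf\sigma(f),\inf\Sigma\big).
\end{equation}

We next expand \eqref{model} for small $\psi$. With $\phi=\Sigma-\gamma$, the traces of $q^j$ satisfy
$$
q^2-q^1=A\gamma\psi,\qquad G^2q^2=-E\cdot\nabla\psi-\mu^2\phi,\qquad G^1q^1=E\cdot\nabla\psi+\mu^1\phi .
$$
The first order expansion of the Dirichlet-Neumann operators \cite{La} reads
$$
G^jq=\la q+(-1)^j\mathcal B(\psi,\la q)+O(\psi^2),
$$
where
\begin{align*}
\mathcal B(\psi,\phi)&=-\la(\psi\phi)-\dv(\psi\nabla\la^{-1}\phi)\\
&=\frac1{2\pi}\int\frac{\psi(x')-\psi(x)-\nabla\psi(x)\cdot(x'-x)}{|x-x'|^3}\,\phi(x')\,dx' .
\end{align*}
Subtracting and adding the equations for $G^jq^j$ gives
\begin{align}
\phi&=-2E\cdot\nabla\psi-A\gamma\la\psi+A\mathcal B(\psi,\phi)+O(\psi^3),\label{e1}\\
\la(q^1+q^2)&=-A\phi-A\gamma\mathcal B(\psi,\la\psi)+O(\psi^3).\label{e2}
\end{align}
The remainders are linear in $(\gamma,E)$ and analytic in $\psi$ from $H^s$ to $H^{s-1}$, with $s$ as large as we like. In particular, they may be differentiated in $\psi$. If $\psi$ vanishes near the origin, the state is
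$$
\big(\gamma+\phi(0),\ E-\tfrac12\nabla(q^1+q^2)(0)\big).
$$

\subsection{Making the field almost tangential}

We may assume $1<\nu\le2$, and we let $\|\cdot\|_*$ be the sum of the three norms in Theorem \ref{space}.

\begin{lemma}\label{amp}
For all $\ep,K>0$ there is $f\in C_c^\infty(\R^2)$, vanishing near the origin, with $\|f\|_*<\ep$ and $\inf\sigma(f)>0$, whose state satisfies $|E|>K\gamma$.
\end{lemma}

\begin{proof}
We first obtain a state with $E\ne0$. Take a nonzero $\psi_0\in C_c^\infty(\{x_1>0\})$. For $(\psi;\gamma,E)=(\eta_0\psi_0;1,0)$, equations \eqref{e1} and \eqref{e2} give
$$
\la(q^1+q^2)=A^2\la\psi-A(1-A^2)\mathcal B(\psi,\la\psi)+O(\eta_0^3).
$$
Moreover $\la^{-1}\mathcal B(\psi,\la\psi)=-\psi\la\psi+\frac12\la(\psi^2)$. So the second component of the state is
$$
\tfrac14A(1-A^2)\,\eta_0^2\,\nabla\la(\psi_0^2)(0)+O(\eta_0^3).
$$
Here $\pa_1\la(\psi_0^2)(0)=-\frac3{2\pi}\int\psi_0^2\,x_1|x|^{-5}dx\ne0$. Fix a small $\eta_0$. Then $f^{(0)}=\eta_0\psi_0$ has $\|f^{(0)}\|_*<\ep/2$, $\inf\sigma>0$ and $E\ne0$.

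Next we amplify the ratio $|E|/\gamma$. Let $\psi_1$ be smooth, radial and supported in $1/2<|x|<1$, with $\frac32A\,\la\psi_1(0)=1$. By linearity and $O(2)$ symmetry, the state of $(\eta\psi_1;\gamma,E)$ has the form $(m_1\gamma,m_2E)$, with scalars $m_1,m_2$ depending only on $\eta$. Use \eqref{e1}, \eqref{e2} and the identity $\nabla^2\la^{-1}\psi_1(0)=-\frac12\la\psi_1(0)I$. They give
$$
m_1=1-A\eta\la\psi_1(0)+O(\eta^2),\qquad m_2=1+\tfrac12A\eta\la\psi_1(0)+O(\eta^2).
$$
Hence $m_2/m_1=1+\eta+O(\eta^2)$. Also, if $|E|\le K\gamma$ and $\eta$ is small in terms of $K$, then
$$
\Sigma(\eta\psi_1;\gamma,E)\ge\gamma-C\eta(\gamma+|E|)\ge\gamma/2 .
$$
Fix such an $\eta>0$. As long as the state of $f^{(j-1)}$ satisfies $|E|\le K\gamma$, put
$$
f^{(j)}=f^{(j-1)}+\eta\delta_j\psi_1(\cdot/\delta_j),\qquad 0<\delta_j\le\delta_{j-1}/2,\quad\delta_0=1 .
$$
By Lemma \ref{zoom} and \eqref{inf}, we can choose $\delta_j$ so small that $\inf\sigma(f^{(j)})>0$ and $|E|/\gamma$ grows by a factor of at least $1+\eta/2$. The process stops after $n\le C/\eta$ steps, where $C$ depends only on $K$ and $f^{(0)}$.

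The added bumps have disjoint supports, so their sum is $O(\eta)$ in $W^{1,\infty}$. Their Littlewood-Paley blocks satisfy
$$
2^{2k}\|\Delta_k(\delta\psi_1(\cdot/\delta))\|_{L^2}\le C\min\big((2^k\delta)^2,(2^k\delta)^{-1}\big).
$$
Since the $\delta_j$ are lacunary and $B^2_{2,\nu}\subset H^2$, it follows that
$$
\|f^{(n)}-f^{(0)}\|_*\le C\eta\,n^{1/\nu}\le C\eta^{1-1/\nu}.
$$
This is less than $\ep/2$ when $\eta$ is small.
\end{proof}

\subsection{The last bump}

\begin{lemma}\label{prof}
There is $\psi\in C_c^\infty(\R^2)$ such that $\pa_1\psi$ attains its minimum, equal to $-1$, only at the origin, and
$$
\mathcal Q(\psi):=\big[-\la\pa_1\psi+\mathcal B(\pa_1\psi,\pa_1\psi)+\mathcal B(\psi,\pa_1^2\psi)\big](0)<0 .
$$
\end{lemma}

\begin{proof}
Suppose $\pa_1\psi$ has minimum $-1$ at the origin, and put $\tilde\psi=\psi-\psi(0)-\nabla\psi(0)\cdot x$. Then
$$
\mathcal Q(\psi)=\frac1{2\pi}\int\frac{(1+\pa_1\psi)^2+\tilde\psi\,\pa_1^2\psi}{|x|^3}\,dx .
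$$
Take any $\psi_2\in C_c^\infty$ with the required property of the minimum. We may assume that
$$
J:=\int\chi(x_2)\,\pa_1^2\psi_2\,|x|^{-3}dx\ne0\qquad\text{for some }\chi\in C_c^\infty(\R\setminus\{0\}).
$$
To arrange this, add to $\psi_2$ a small nonnegative bump far away on the $x_2$ axis, where $\pa_1^2|x|^{-3}<0$, and localize $\chi$ at that bump.

Let $\omega\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and set
$$
\psi=\psi_2+M\chi(x_2)\,\omega(x_1/R).
$$
Fix $M$ and let $R\to\infty$. The derivative $\pa_1\psi$ differs from $\pa_1\psi_2$ only where $R\le|x_1|\le2R$, and there it is $O(1/R)$. So the property of the minimum persists. That region contributes $O(R^{-2})$ to the change in $\mathcal Q$. Hence $\mathcal Q(\psi)\to\mathcal Q(\psi_2)+MJ/2\pi$, which is negative for a suitable $M$.
\end{proof}

The second horizontal variable is essential here. For functions of one variable, the analogous integral is a positive multiple of $\int\tilde\psi^2x^{-4}dx$.

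\subsection{Proof of Theorem \ref{space}}

Let $\psi$ be as in Lemma \ref{prof}. For small $\eta>0$ and $\theta\in[1/2,2]$, put $\Sigma_\theta=\Sigma(\theta\eta\psi;\eta,-e_1/2)$. By \eqref{e1} and its derivative with respect to the profile, uniformly in $x$ and $\theta$,
\begin{align*}
\Sigma_\theta&=\eta(1+\theta\pa_1\psi)+O(\eta^2),\\
\dot\Sigma_\theta&=A^{-1}\pa_1\Sigma_\theta+\eta^2\big[-\theta\la\pa_1\psi+\theta^2\mathcal B(\pa_1\psi,\pa_1\psi)+\theta^2\mathcal B(\psi,\pa_1^2\psi)\big]+O(\eta^3).
\end{align*}
Suppose $\Sigma_\theta(x)=\inf\Sigma_\theta=0$. Then $\pa_1\Sigma_\theta(x)=0$, and the first formula forces $(\theta,x)\to(1,0)$ as $\eta\to0$. Hence $\eta^{-2}\dot\Sigma_\theta(x)\to\mathcal Q(\psi)<0$. So there is $\eta_1>0$ such that, for $0<\eta<\eta_1$,
\begin{equation}\label{mc}
\inf\Sigma_{1/2}>0>\inf\Sigma_2,\qquad\dot\Sigma_\theta(x)<0\ \text{ whenever }\ \Sigma_\theta(x)=\inf\Sigma_\theta=0 .
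\end{equation}

By Lemma \ref{amp}, there is $f$ with $\|f\|_*<\ep/4$ and $\inf\sigma(f)>0$ for which $\eta:=\gamma/(2|E|)$ is as small as we like. After a rotation, its state is $2|E|(\eta,-e_1/2)$. Consider the path
$$
f_\theta=f+\delta\theta\eta\,\psi(\cdot/\delta),\qquad1/2\le\theta\le2 .
$$
The norms $\|\delta\psi(\cdot/\delta)\|_*$ are bounded for $\delta\le1$. So we may fix $f$ with $\eta<\eta_1$ so small that $\|f_\theta\|_*<\ep/2$ for all $\theta$ and all $\delta\le1$.

For small $\delta$ this path is $\sigma$-crossing. Property 1 follows from \eqref{inf} and \eqref{mc}. Suppose property 2 failed at points $(\theta_\delta,\delta x_\delta)$ with $\delta\to0$. By Lemma \ref{zoom}(a) and $\inf\sigma(f)>0$, the points $x_\delta$ are bounded. Passing to a subsequence and using Lemma \ref{zoom}(a) and (c), we find $(\theta,x)$ with $\Sigma_\theta(x)=\inf\Sigma_\theta=0$ and $\dot\Sigma_\theta(x)\ge0$. This contradicts \eqref{mc}.

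Fix such a $\delta$, and recall that $\|\cdot\|_*\le C\|\cdot\|_4$. Lemma \ref{cross} gives an analytic solution with $\|f^*(t)\|_*<3\ep/4$ on an interval of length less than $\ep$, along which $\inf\sigma$ passes from positive to negative values. By Proposition \ref{stab}, all data in a small $H^4$ ball around $f^*(-T)$ have the required properties. \qed

\begin{thebibliography}{99}

\bibitem{AMW} H. Abels, B.-V. Matioc and C. Walker. Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$. arXiv:2612.15014 (2026).

\bibitem{AM} T. Alazard and G. M\'etivier. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. \emph{Comm. Partial Differential Equations} 34 (2009).

\bibitem{An} S. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{BCG} L. Berselli, D. C\'ordoba and R. Granero-Belinch\'on. Local solvability and turning for the inhomogeneous Muskat problem. \emph{Interfaces Free Bound.} 16 (2014).

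\bibitem{Cam} S. Cameron. Global wellposedness for the 3D Muskat problem with medium size slope. Preprint (2020).

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo. Breakdown of smoothness for the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 208 (2013).

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez. Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012). arXiv:1102.1902.

\bibitem{CCG} A. C\'ordoba, D. C\'ordoba and F. Gancedo. Interface evolution: the Hele-Shaw and Muskat problems. \emph{Ann. of Math.} 173 (2011).

\bibitem{CGZ} D. C\'ordoba, J. G\'omez-Serrano and A. Zlato\v s. A note on stability shifting for the Muskat problem. \emph{Philos. Trans. Roy. Soc. A} 373 (2015).

\bibitem{DGN} H. Dong, F. Gancedo and H. Q. Nguyen. Global well-posedness for the one-phase Muskat problem. \emph{Comm. Pure Appl. Math.} 76 (2023).

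\bibitem{FN} P. Flynn and H. Q. Nguyen. The vanishing surface tension limit of the Muskat problem. \emph{Comm. Math. Phys.} 382 (2021).

\bibitem{GGPS} F. Gancedo, E. Garc\'ia-Ju\'arez, N. Patel and R. M. Strain. On the Muskat problem with viscosity jump: global in time results. \emph{Adv. Math.} 345 (2019).

\bibitem{GL} F. Gancedo and O. Lazar. Global well-posedness for the three dimensional Muskat problem in the critical Sobolev space. \emph{Arch. Ration. Mech. Anal.} 246 (2022).

\bibitem{GT} D. Gilbarg and N. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{GG} J. G\'omez-Serrano and R. Granero-Belinch\'on. On turning waves for the inhomogeneous Muskat problem: a computer-assisted proof. \emph{Nonlinearity} 27 (2014).

\bibitem{H} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{La} D. Lannes. \emph{The Water Waves Problem}. American Mathematical Society, 2013.

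\bibitem{LM} J.-L. Lions and E. Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications I}. Springer, 1972.

\bibitem{LVM} P. Luna-Velasco and F. Mengual. Mixing zone dynamics for the Saffman-Taylor instability with viscosity jump. arXiv:2610.34504 (2026).

\bibitem{MP} B.-V. Matioc and G. Prokert. The $N$-dimensional gravity driven Muskat problem. arXiv:2602.09786 (2026).

\bibitem{Me} N. G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).

\bibitem{Ng} H. Q. Nguyen. Global solutions for the Muskat problem in the scaling invariant Besov space $\dot B^1_{\infty,1}$. \emph{Adv. Math.} 394 (2022). arXiv:2103.14535.

\bibitem{NP} H. Q. Nguyen and B. Pausader. A paradifferential approach for well-posedness of the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{Ni} T. Nishida. A note on a theorem of Nirenberg. \emph{J. Differential Geometry} 12 (1977).

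\bibitem{O} F. Otto. Evolution of microstructure in unstable porous media flow: a relaxational approach. \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem{Y} Y. C. Yortsos. A theoretical analysis of vertical flow equilibrium. \emph{Transport in Porous Media} 18 (1995).

\bibitem{Z} A. Zlato\v s. The 2D Muskat problem II: stable regime small data singularity on the half-plane. Preprint (2024).

\end{thebibliography}
\end{document}
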